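\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\confdim}{\operatorname{confdim}}

\begin{document}

\title{One-sided spectral gaps and rigidity for actions on Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We strengthen Nowak's criterion for the vanishing of $H^1(G,\pi)$ for isometric representations on a Banach space. The space is arbitrary, and the Poincar\'e inequality on the link is required only for functions that violate a second, resolvent inequality. As a consequence, a bound on the second largest eigenvalue of the links gives fixed points on any prescribed uniformly curved space, with no condition on the negative spectrum. For random groups of density $1/4<d<1/2$ and relator length $l$, we prove fixed point properties on $L_p$ for $p$ up to order $l/(1-2d)$. This order is optimal, both in $l$ and as $d\to1/2$. Together with work of Mackay and Frost, it determines the conformal dimension of a random group up to a universal factor at every density below $1/2$.

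\medskip\noindent\textbf{Keywords.} Poincar\'e inequality; \.Zuk's criterion; affine isometric action; random group; conformal dimension.
\end{abstract}

\section{Introduction}

A group $G$ has property $(F_X)$, for a Banach space $X$, if each of its affine isometric actions on $X$ has a fixed point. Equivalently, $H^1(G,\pi)=0$ for all isometric representations $\pi$ on $X$. For Hilbert spaces this is property (T). \.Zuk's criterion \cite{zuk} deduces it from the inequality $\lambda_2<1/2$, where $\lambda_2$ is the second largest eigenvalue of the random walk on the link graph $\mathcal L(S)$ of a generating set $S$.

Nowak \cite[Theorem 1.1]{nowak} carried the method over to reflexive spaces. He proved $(F_X)$ when the Poincar\'e constants of the link satisfy both $2^{-1/p}\kappa_p(S,X)<1$ and $2^{-1/p^*}\kappa_{p^*}(S,X^*)<1$. Write $A$ for the Markov operator of the link, $M$ for the mean, and $N=A-M$. The following improvements are known.
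\begin{enumerate}
\item One Poincar\'e inequality suffices, reflexivity is unnecessary, and the mean in that inequality may be replaced by the best approximating constant \cite{bourdon,opp14,dlds}.
\item De Laat and de la Salle \cite{dlds} obtained $(F_X)$ for uniformly curved $X$ when \emph{all} eigenvalues of $N$ are close to $0$. Oppenheim \cite{oppG} showed that $\|N\|<1/2$ on $L_2(S;X)$ is enough, for reflexive $X$.
\item For tripartite $2$-complexes, Oppenheim \cite{oppP} allowed the eigenvalue $-1$, provided the rest of $N$ has norm less than $1/13$ on $L_2(S;X)$.
\end{enumerate}
Unlike \.Zuk's hypothesis, those in (2) and (3) restrict the negative part of the spectrum. Our main result makes it possible to remove this restriction. The norms in it are $L_p$-norms for the probability measures on the vertices and the edges of the link; see Section \ref{sec:actions}.

\begin{thm}\label{main}
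Let $X$ be any Banach space. Let $G$ be generated by a finite symmetric set $S$, with an admissible weight on $\mathcal L(S)$. Suppose that, for some $1\le p<\infty$ and $\rho<1$, every $f:S\to X$ satisfies at least one of the inequalities
\begin{align}
\|f-Mf\|&\le\rho\,\|\nabla f\|,\tag{P}\label{P}\\
\|Nf\|&\le\rho\,\|f-Nf\|.\tag{R}\label{R}
\end{align}
Then $H^1(G,\pi)=0$ for every isometric representation $\pi$ of $G$ on $X$.
\end{thm}

Inequality \eqref{P} always holds with $\rho=2^{-1/p}\kappa_p(S,X)$, so Theorem \ref{main} contains Nowak's theorem. Inequality \eqref{R} is the new ingredient. It follows from the hypothesis in (2), and from the one in (3) with $1/13$ relaxed to $1/3$. On a Hilbert space it is exactly \.Zuk's condition. We make no claim to recover the variant of (1) with the best constant.

The main point is that \eqref{R} follows from a bound on $\lambda_2$ alone.

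\begin{thm}\label{onesided}
Let $G$ act properly and cocompactly on a connected, locally finite, pure $2$-dimensional simplicial complex, and suppose that every vertex link has $\lambda_2\le\lambda$. Alternatively, let $G$ be as in Theorem \ref{main}, with $\lambda_2\le\lambda$ for $\mathcal L(S)$.
\begin{enumerate}
\item[(i)] For each uniformly curved space $X$ there is $\lambda(X)>0$ such that $\lambda\le\lambda(X)$ implies $(F_X)$.
\item[(ii)] If $p\ge2$ and $\lambda\le2^{-4p-7}$, then $G$ has $(F_X)$ for every $L_p$-space $X$.
\end{enumerate}
\end{thm}

Uniformly curved spaces were introduced by Pisier \cite{pisier}. They include the commutative and noncommutative $L_p$-spaces for $1<p<\infty$. To our knowledge, conclusions of this kind from a one-sided gap were available only for partite complexes \cite{oppP} and for complexes of large dimension \cite{oppG}. The exponential dependence in (ii) is necessary (Remark \ref{sharp}).

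Nowak applied his criterion to random groups and to the question of Gromov and Pansu on their conformal dimension. Consider a random group with $m\ge2$ generators and $\lfloor(2m-1)^{dl}\rfloor$ relators of length $l$. Let $p_G$ be the supremum of those $p$ for which $G$ has $(F_X)$ for all $L_p$-spaces $X$. We abbreviate ``with probability tending to $1$ as $l\to\infty$'' to a.a.s. Property (T) fails a.a.s.\ for $d<1/4$ \cite{ashcroft}. Oppenheim recently proved that it holds for $d>1/4$, with $p_G\ge c_{m,d}\sqrt{l/\log l}$ \cite{oppT}. For $d>1/3$ and $3\mid l$, he had obtained a lower bound of order $(d-\frac13)\,l\log(2m-1)$ \cite{oppP}. In the other direction, \cite{bp} and \cite[Proposition 1.7]{mac12} give
\begin{equation}\label{upper}
p_G\le\confdim(\partial G)\le24\,\frac{l\log(2m-1)}{1-2d}\qquad\text{a.a.s.}
\end{equation}
Here $\confdim$ is the Ahlfors regular conformal dimension. This leaves two gaps: in the growth with $l$ when $d\le1/3$, and by a factor $(1-2d)^{-1}$ when $d$ is near $1/2$. We close both.

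\begin{thm}\label{random}
Let $m\ge2$, $1/4<d<1/2$ and $\tau=d-1/4$. Then a.a.s.\ a random group has $(F_X)$ for all $L_p$-spaces $X$ with
\[
2\le p\le10^{-5}\,\frac{\tau}{|\log\tau|}\cdot\frac{l\log(2m-1)}{1-2d}.
\]
Moreover, for each uniformly curved space $X$, it a.a.s.\ has $(F_X)$.
\end{thm}

The last assertion was proved in \cite{oppT} under a decay condition on the curvature modulus of $X$.

\begin{cor}\label{conf}
There is a universal constant $C$ such that, for all $m\ge2$ and $0<d<1/2$, a.a.s.
\[
\frac1C\cdot\frac{d\,l}{(1-2d)|\log d|}\le\frac{\confdim(\partial G)}{\log(2m-1)}\le C\cdot\frac{d\,l}{(1-2d)|\log d|}.
\]
\end{cor}

The upper bound, and the lower bound without the factor $(1-2d)^{-1}$, are due to Mackay, Frost and Oppenheim \cite{mac12,mac16,frost,oppP}. The divergence at density $1/2$ is what is new.

Theorem \ref{random} uses a variant of the two-sided case of Theorem \ref{main} for longer closed paths. Near density $1/2$ we apply it to triangles filled by van Kampen diagrams with about $(1-2d)^{-2}$ cells. We do not determine the order of $p_G$ as $d$ decreases to $1/4$, and we do not treat general superreflexive spaces.

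\section{Actions on Banach spaces}\label{sec:actions}

All Banach spaces are regarded as real.

\subsection{Link graphs}
The link $\mathcal L(S)$ has vertex set $S$ and oriented edges $E=\{(s,t)\in S\times S:s^{-1}t\in S\}$. A weight is a symmetric function $\omega:E\to[0,\infty)$ with positive degrees $\nu(s)=\sum_t\omega(s,t)$. We normalize it to have total mass $1$. As in \cite{nowak}, it is \emph{admissible} if
\[
\nu(s)=\nu(s^{-1})\qquad\text{and}\qquad\nu(r)=\sum_{s^{-1}t=r}\omega(s,t).
\]
For $f:S\to X$ put $Mf=\sum_s\nu(s)f(s)$, and
\[
\|f\|^p=\sum_s\nu(s)\|f(s)\|^p,\qquad\|\nabla f\|^p=\sum_{(s,t)\in E}\omega(s,t)\|f(s)-f(t)\|^p.
\]
Vectors of $X$ are identified with constant functions.

To define the random walk, we average $\omega$ over the corners of each triangle:
\[
\widetilde\omega(s,t)=\tfrac13\big(\omega(s,t)+\omega(s^{-1},s^{-1}t)+\omega(t^{-1},t^{-1}s)\big).
\]
By admissibility, each of the three terms sums over $t$ to $\nu(s)$. Thus $\widetilde\omega$ is a symmetric weight with degrees $\nu$, and
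\begin{equation}\label{corner}
\widetilde\omega(s,t)=\widetilde\omega(s^{-1},s^{-1}t).
\end{equation}
For the constant weight, and for any weight that counts corners of triangles, $\widetilde\omega=\omega$. Set
\[
Af(s)=\frac1{\nu(s)}\sum_t\widetilde\omega(s,t)f(t),\qquad N=A-M.
\]

\subsection{Cocycles}
Let $\pi$ be an isometric representation on $X$. A cocycle is a map $f:G\to X$ with $f(gh)=f(g)+\pi_gf(h)$. Restriction to $S$ identifies the cocycles with a closed subspace $Z$ of $L_p(S;X)$. The operator $Qf(s)=\pi_sf(s^{-1})$ is an isometry of $L_p(S;X)$. The coboundary map $\delta:X\to Z$ is $\delta v=v-Qv$.

\begin{lem}\label{identities}
Every $f\in Z$ satisfies $Qf=-f$, $\|\nabla f\|=\|f\|$ and $f=Af-QAf$.
\end{lem}
\begin{proof}
The first identity is $f(ss^{-1})=0$. For $(s,t)\in E$ we have $f(t)-f(s)=\pi_sf(s^{-1}t)$. Taking norms and using admissibility gives the second identity. Averaging over $t$ with the weights $\widetilde\omega(s,t)/\nu(s)$, and using \eqref{corner}, gives $Af-f=QAf$.
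\end{proof}

\subsection{A sufficient condition for vanishing}
The next statement takes the place of the duality argument in \cite{nowak}.

\begin{prop}\label{below}
Suppose that $\|\delta Mf\|\ge c\|f\|$ for some $c>0$ and all $f\in Z$. Then $\delta M$ is invertible on $Z$. In particular, $\delta$ is onto and $H^1(G,\pi)=0$.
\end{prop}
\begin{proof}
On $X$ we have $M\delta=I-MQ$ with $\|MQ\|\le1$. So $\varepsilon+M\delta$ is invertible for every $\varepsilon>0$. Then $\varepsilon+\delta M$ is invertible on $Z$, with inverse
\[
J=\varepsilon^{-1}\big(I-\delta(\varepsilon+M\delta)^{-1}M\big).
\]
Take $\varepsilon=c/3$. The hypothesis gives $\|J\|\le(c-\varepsilon)^{-1}$, so $\|\varepsilon J\|\le1/2$. Hence $\delta M=(\varepsilon+\delta M)(I-\varepsilon J)$ is invertible.
\end{proof}

\section{The resolvent inequality}\label{sec:resolvent}

In this section $A$ is any reversible Markov operator on a finite probability space $(S,\nu)$. When $I-N$ is invertible, \eqref{R} holds for all $f$ if and only if $\|N(I-N)^{-1}\|\le\rho$ on $L_p(S;X)$.

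We use the following moduli. Consider the scalar operators between finite probability spaces that have norm at most $1$ on $L_1$ and $L_\infty$, and norm at most $\varepsilon$ on $L_2$. Let $\Delta_{p,X}(\varepsilon)$ be the supremum of their norms on $X$-valued $L_p$. A uniformly curved space satisfies $\Delta_{2,X}(\varepsilon)\to0$ as $\varepsilon\to0$, and this is all we use about such spaces. If $X$ is an $L_p$-space with $p\ge2$, then $\Delta_{p,X}(\varepsilon)\le\varepsilon^{2/p}$ by the Riesz--Thorin and Fubini theorems.

\subsection{Hilbert spaces, two-sided gaps and bipartite links}
If $X$ is a Hilbert space and $p=2$, the best constant in \eqref{R} is $\max|\mu|/(1-\mu)$, taken over the eigenvalues $\mu$ of $N$. It is less than $1$ exactly when $\lambda_2<1/2$. The hexagonal link of $\ZZ^2$ therefore shows that $\rho=1$ cannot be allowed in Theorem \ref{main}.

For general $X$, if $\|N\|\le\lambda<1/2$ on $L_p(S;X)$, then \eqref{R} holds with $\rho=\lambda/(1-\lambda)<1$.

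Suppose next that the link is bipartite. Let $K$ be the orthogonal projection onto the function equal to $\pm1$ on the two sides, and put $B=N+K$. Then $KB=BK=0$, so
\[
N(I-N)^{-1}=-\tfrac12K+B(I-B)^{-1}.
\]
Since $K$ is a contraction on $L_p(S;X)$, inequality \eqref{R} holds with $\rho<1$ whenever $\|B\|<1/3$.

For example, the complete bipartite graph $K_{n,n}$ satisfies \eqref{R} with $\rho=1/2$ for all $X$ and $p$. For $n\ge3$ and large $p$, it fails \eqref{P} with $\rho=1$, even for scalars. To see this, take $f=0$ on one side, and $f=1$ on the other side except for one value $-1$.

\subsection{One-sided gaps}
Assume from now on that $\lambda_2\le\lambda$, where $0<\lambda\le1/4$. Write $N=N_+-N_-$ for the decomposition into positive and negative parts on $L_2(S)$. Then $\|N_+\|\le\lambda$ and $\|N_-\|\le1$. The operator $N_-$ need not be small, but the positivity of $A$ forces it to be smoothing. A related phenomenon, that few large positive eigenvalues allow only few large negative ones, appears in \cite{bhsv}.

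\begin{lem}\label{smooth}
For every $g:S\to\RR$,
\[
\big\|\big(|N_-^{1/2}g|-\|g\|_2\big)_+\big\|_2\le\sqrt{2\lambda}\,\|g\|_2.
\]
\end{lem}
\begin{proof}
For $h\ge0$ we have
\[
0\le\langle h,Ah\rangle\le\|h\|_1^2+\lambda\|h\|_2^2-\|N_-^{1/2}h\|_2^2.
\]
Splitting an arbitrary $h$ into its positive and negative parts gives
\[
\|N_-^{1/2}h\|_2\le\|h\|_1+\sqrt{2\lambda}\,\|h\|_2.
\]
Now let $\|g\|_2=1$, $u=N_-^{1/2}g$ and $h=\operatorname{sign}(u)(|u|-1)_+$. Then
\[
\|h\|_1+\|h\|_2^2=\langle h,u\rangle\le\|N_-^{1/2}h\|_2\le\|h\|_1+\sqrt{2\lambda}\,\|h\|_2.
\]
Hence $\|h\|_2\le\sqrt{2\lambda}$.
\end{proof}

In both cases below we prove, for some $\varepsilon<1/4$ and all $f$, that
\begin{equation}\label{half}
\|Nf\|\le\tfrac12\|f-Nf\|+\varepsilon\|f\|.
\end{equation}
Since $\|f\|\le\|f-Nf\|+\|Nf\|$, this implies \eqref{R} with $\rho=(\frac12+\varepsilon)/(1-\varepsilon)<1$.

\subsection{$L_p$-spaces}
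\begin{prop}\label{Lp}
If $p\ge2$ and $\lambda\le2^{-4p-7}$, then there is $\rho<1$ such that \eqref{R} holds for all $f$ with values in an $L_p$-space.
\end{prop}
\begin{proof}
By Fubini's theorem, it suffices to prove \eqref{R} for real-valued $f$. For any real function $u$, Lemma \ref{smooth} applied to $g=N_-^{1/2}u$ gives a function $r_u\ge0$ with
\begin{equation}\label{pointwise}
|Nu|\le\|N_-^{1/2}u\|_2+r_u,\qquad\|r_u\|_2\le(\lambda+\sqrt{2\lambda})\|u\|_2\le2\sqrt\lambda\,\|u\|_2.
\end{equation}
Let $\|f\|_p=1$ and $\Sigma=\{r_f>1/8\}$. Then $\nu(\Sigma)^{1/2}\le16\sqrt\lambda$. Since $\sqrt\kappa\le(1+\kappa)/2$ for $\kappa\ge0$, the spectral theorem gives
\[
\|N_-^{1/2}f\|_2\le\tfrac12\|f-Nf\|_2\le\tfrac12\|f-Nf\|_p.
\]
So $|Nf|\le\frac12\|f-Nf\|_p+\frac18$ outside $\Sigma$.

With $\Sigma$ fixed, consider the linear operator $u\mapsto1_\Sigma Nu$. Its norm is at most $2$ on $L_\infty$. By \eqref{pointwise}, its norm on $L_2$ is at most $\nu(\Sigma)^{1/2}+2\sqrt\lambda\le18\sqrt\lambda$. Interpolation bounds its norm on $L_p$ by $2(81\lambda)^{1/p}<1/8$. This proves \eqref{half} with $\varepsilon=\frac18+2(81\lambda)^{1/p}$.
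\end{proof}

\subsection{Uniformly curved spaces}
Kernels of operators are taken with respect to $\nu$.

\begin{lem}\label{structure}
Let $r\ge3$ be an integer, and suppose that $2\lambda(3r)^r\le r^{-2}$. Then there is a positive semidefinite kernel $K$ with $|K(s,t)|\le1$ and $\|N+K\|\le14/r$ on $L_2(S)$.
\end{lem}
\begin{proof}
Let $\kappa_1\ge\kappa_2\ge\cdots$ be the eigenvalues of $N_-$, with orthonormal eigenfunctions $e_i$. Extend both lists by zeros. Put $\zeta(s)=(\sqrt{\kappa_i}\,e_i(s))_{i\le r}\in\RR^r$, and let $\xi(s)$ be the point of the unit ball nearest to $\zeta(s)$.

For a unit vector $\theta$ we have $\langle\theta,\zeta\rangle=N_-^{1/2}\sum_i\theta_ie_i$. So Lemma \ref{smooth} gives $\|(\langle\theta,\zeta\rangle-1)_+\|_2\le\sqrt{2\lambda}$. Choose a $(1/r)$-net $\Theta$ of the unit sphere with $|\Theta|\le(3r)^r$. Pointwise,
\[
|\zeta-\xi|=(|\zeta|-1)_+\le\frac{|\zeta|}r+\max_{\theta\in\Theta}\,(\langle\theta,\zeta\rangle-1)_+.
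\]
Hence $\|\zeta-\xi\|_2\le(\|\zeta\|_2+1)/r$. Since $\|\xi\|_2\le1$, it follows that $\|\zeta\|_2\le2$ and $\|\zeta-\xi\|_2\le3/r$.

Now $\sum_{i\le r}\kappa_i=\|\zeta\|_2^2\le4$, so $\kappa_{r+1}\le4/r$. Thus the kernel $\langle\zeta(s),\zeta(t)\rangle$ is within $4/r$ of $N_-$ in operator norm. It is within $9/r$ of $K(s,t)=\langle\xi(s),\xi(t)\rangle$ in Hilbert--Schmidt norm. Finally, $\|N_+\|\le\lambda\le1/r$.
\end{proof}

\begin{prop}\label{curved}
If $X$ is uniformly curved, there are $\lambda(X)>0$ and $\rho<1$ such that $\lambda_2\le\lambda(X)$ implies \eqref{R}, with $p=2$, for all $f:S\to X$.
\end{prop}
\begin{proof}
Choose $r\ge3$ with $\Delta_{2,X}(5/r)<1/18$. Take $\lambda(X)$ and $K$ from Lemma \ref{structure}. The operator $B=N+K$ has norm at most $3$ on $L_1$ and $L_\infty$. So its norm on $L_2(S;X)$ is at most $3\Delta_{2,X}(5/r)<1/6$.

Let $\Psi=K(I+K)^{-1}$. Since $\kappa^2/(1+\kappa)^2\le\kappa/4$ for $\kappa\ge0$, the operator $K/4-\Psi^2$ is positive semidefinite. Its diagonal entries are therefore nonnegative, that is,
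\[
\sum_t\nu(t)\Psi(s,t)^2\le\tfrac14K(s,s)\le\tfrac14.
\]
By the Cauchy--Schwarz inequality, $\|\Psi\|\le1/2$ on $L_2(S;X)$. Since $(I+K)f=f-Nf+Bf$, we have
\[
Nf=Bf-Kf=Bf-\Psi(f-Nf+Bf).
\]
This gives \eqref{half} with $\varepsilon=\frac92\Delta_{2,X}(5/r)<1/4$.
\end{proof}

\section{Vanishing of cohomology}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
Let $f\in Z$, and put $h=\delta Mf=Mf-QMf$. Lemma \ref{identities} gives the two identities
\[
2f=h+(I-Q)(f-Mf),\qquad f-Nf=h-QNf.
\]
If $f$ satisfies \eqref{P}, then $\|f-Mf\|\le\rho\|f\|$. The first identity then yields $\|h\|\ge2(1-\rho)\|f\|$.

If $f$ satisfies \eqref{R}, the second identity yields $\|h\|\ge(1-\rho)\|f-Nf\|$. In this case we also have $\|f\|\le(1+\rho)\|f-Nf\|$.

In both cases
\begin{equation}\label{apriori}
\|\delta Mf\|\ge\frac{1-\rho}{1+\rho}\,\|f\|,
\end{equation}
and Proposition \ref{below} applies.
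\end{proof}

\subsection{Actions on complexes}
\begin{prop}\label{complex}
Let $G$ act on a complex as in Theorem \ref{onesided}. Suppose that \eqref{R} holds for all $X$-valued functions on all vertex links, with the same $p$ and the same $\rho<1$. Then $G$ has $(F_X)$.
\end{prop}
\begin{proof}
Fix an affine isometric action with linear part $\pi$. Let $C^1$ be the space of functions on oriented edges with $f(gu,gv)=\pi_gf(u,v)$. Give it the norm
\[
\|f\|^p=\sum_{(u,v)}\frac{n(u,v)}{|G_{(u,v)}|}\,\|f(u,v)\|^p.
\]
The sum runs over orbit representatives, and $n(u,v)$ is the number of triangles containing the edge.

The operator $Qf(u,v)=f(v,u)$ is an isometry. Let $A$, $M$ and $N$ act on $f(u,\cdot)$ in the link of each vertex $u$. Grouping the sum by the orbit of $u$ shows that \eqref{R} holds on $C^1$. It also shows that $M$ is a contraction onto the subspace $C^0$ of functions depending only on $u$.

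Let $Z\subset C^1$ be defined by $f(u,w)=f(u,v)+f(v,w)$ on all ordered triangles, and let $\delta=I-Q:C^0\to Z$. Averaging over $w$ gives $f=Af-QAf$ for $f\in Z$. The proofs of \eqref{apriori} and Proposition \ref{below} now apply, with $C^0$ in place of $X$. They give $\delta C^0=Z$.

Vertex stabilizers are finite, so there is a map $y$ from the vertices to $X$ that is equivariant for the affine action. The function $y(u)-y(v)$ belongs to $Z$, so it equals $x(u)-x(v)$ for some $x\in C^0$. By connectedness, $y-x$ is constant. It is equivariant for the affine action, so its value is a fixed point.
\end{proof}

Theorem \ref{onesided} follows by combining Propositions \ref{Lp} and \ref{curved} with Theorem \ref{main} and Proposition \ref{complex}.

\begin{rem}\label{sharp}
Random triangular groups on $m$ generators at density $0.4$ have links with $\lambda_2\le m^{-c}$ \cite[Proposition 7.5]{dlds}. Their conformal dimension is $O(\log m)$ \cite[Proposition 10.6]{dm}. By \cite{bp}, the bound $2^{-4p-7}$ therefore cannot be replaced by $e^{-o(p)}$.
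\end{rem}

\section{Hyperbolic groups}

Let $G$ be the quotient of the free group $F_m$ by a uniformly random set $R$ of $\lfloor(2m-1)^{dl}\rfloor$ cyclically reduced words of length $l$. The parameters $m$ and $d$ are fixed, and asymptotic notation refers to $l\to\infty$. We prove the following quantitative statement.

\begin{prop}\label{quant}
Let $1/4<d<1/2$, $\tau=d-1/4$, and
\[
\varepsilon_l=(2m-1)^{-10^{-4}\tau l/(1-2d)}.
\]
A.a.s.\ $G$ has $(F_X)$ simultaneously for all $X$ such that $\Delta_{p,X}(\varepsilon_l)\le\tau/300$ for some $1\le p<\infty$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{random} and Corollary \ref{conf}]
For a uniformly curved space, the hypothesis of Proposition \ref{quant} holds when $l$ is large. For an $L_p$-space it holds if $\varepsilon_l^{2/p}\le\tau/300$. Since $\log(300/\tau)\le6|\log\tau|$, this covers the range in Theorem \ref{random}.

For $d\ge1/3$, the lower bound in Corollary \ref{conf} follows from Theorem \ref{random} and \eqref{upper}. The remaining bounds follow from \cite[Theorem 1.1]{frost}, which incorporates \cite{mac12,mac16}. It states that a.a.s.
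\[
\frac{d(1-2d)^5\,l}{C|\log(d(1/2-d))|}\le\frac{\confdim(\partial G)}{\log(2m-1)}\le\frac{Cd\,l}{(1-2d)|\log d|}.\qedhere
\]
\end{proof}

\subsection{A criterion for pentagons}
In the rest of this section, finite sets carry the uniform probability measure, and $\EE$ with a subscript denotes an average.

Let $S,U,U',V,V'$ be finite sets, each with a map to a group $H$ that we omit from the notation. Assume that $S$ generates $H$ and has an involution compatible with inversion. Given an affine isometric action of $H$ on $X$, put $\cE(x)=(\EE_s\|sx-x\|^p)^{1/p}$.

\begin{lem}\label{pentagon}
Let $L\ge1$ and $\eta=1/(20L)$. Suppose that $(\EE_u\|ux-x\|^p)^{1/p}\le L\cE(x)$ for all $x$, and likewise for $U'$, $V$ and $V'$. Fix $g,g'\in H$, and let $W\ge0$ be a function on $S\times U\times U'\times V\times V'$ supported on the solutions of
\[
s\,g\,u\,u'=g'\,v\,v'.
\]
Put $K(s,u;u')=\EE_{v,v'}W$ and $K'(s,v;v')=\EE_{u,u'}W$. Assume that:
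\begin{enumerate}
\item[(i)] $|\EE_{u'}K-1|\le\eta$ and $|\EE_{v'}K'-1|\le\eta$ everywhere;
\item[(ii)] the integral operators
\begin{align*}
K-1&:L_p(U';X)\to L_p(S\times U;X),\\
K'-1&:L_p(V';X)\to L_p(S\times V;X)
\end{align*}
have norm at most $\eta$.
\end{enumerate}
Then the action has a fixed point.
\end{lem}
\begin{proof}
Fix $x$, and put $f(h)=hx-x$ and $w(s)=\EE_{u,u',v,v'}W$. By (i), $|w(s)-1|\le\eta$. Define
\begin{align*}
y&=\EE_{u,u'}\,uu'x,&y(s)&=w(s)^{-1}\EE_{u,u'}\,K(s,u;u')\,uu'x,\\
z&=\EE_{v,v'}\,vv'x,&z(s)&=w(s)^{-1}\EE_{v,v'}\,K'(s,v;v')\,vv'x.
\end{align*}
The support condition gives $sg\,y(s)=g'z(s)$. From $uu'x-x=f(u)+\pi_uf(u')$ we obtain
\[
w(s)(y(s)-x)-(y-x)=\EE_u\big[(\EE_{u'}K-1)f(u)+\pi_u((K-1)f)(s,u)\big].
\]
The right side has norm at most $2\eta L\cE(x)$ in $L_p(S;X)$. Also $\|y-x\|\le2L\cE(x)$. Therefore
\[
\|y(\cdot)-y\|_p\le\frac{4\eta L}{1-\eta}\,\cE(x)\le\tfrac14\cE(x).
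\]
The same holds for $z$. Hence $(\EE_s\|sgy-g'z\|^p)^{1/p}\le\frac12\cE(x)$.

As in \cite{opp14,dlds}, we pass to a midpoint, $x'=(gy+g'z)/2$. We have
\[
\|sx'-x'\|\le\tfrac12\|sgy-g'z\|+\tfrac12\|s^{-1}gy-g'z\|,
\]
so $\cE(x')\le\frac12\cE(x)$. The point $x'$ is a fixed convex combination of finitely many $H$-translates of $x$. Thus $\|x'-x\|\le C\cE(x)$, with $C$ independent of $x$. Iterating $x\mapsto x'$ gives a Cauchy sequence, and its limit is fixed.
\end{proof}

\subsection{Blocks}
As in \cite{kk}, we ensure that words are reduced by prescribing the end letters of their blocks. Let $a,b$ be two of the free generators. Let $\cA_j$ be the set of reduced words of length $j$ that begin with $a$ and end with $a^{-1}$. Define $\cB_j$ in the same way with $b$. These sets are symmetric. They have the same size $(2m-1)^{j+O(1)}$, and this size is nondecreasing in $j$. Alternating products of the two kinds of blocks are reduced.

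\begin{lem}\label{even}
For $j\ge6$, the elements $w_1w_2^{-1}$ with $w_1,w_2\in\cA_j$ generate the subgroup of $F_m$ consisting of the words of even length.
\end{lem}
\begin{proof}
Call the generated subgroup $H_0$. It consists of even words. Take two reduced words that begin with $a$ and have the same length $i\in\{2,3\}$. They can be extended to elements of $\cA_j$ by a common suffix. So all such words of length $i$ lie in one right coset $o_i$ of $H_0$.

Every letter $z$ extends some such word of length $2$ without cancellation. Hence $o_2z=o_3$, and so $o_3z^{-1}=o_2$, for all letters $z$. It follows that there are at most two cosets.
\end{proof}

We also use a standard coupling. Select each cyclically reduced word of length $l$ independently, with a common probability $o((2m-1)^{-(1-d)l})$. The selected set a.a.s.\ has at most $|R|$ elements, and it is uniformly distributed given its size. We may therefore assume that it is a.a.s.\ contained in $R$.

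\subsection{Densities away from $1/2$}
\begin{proof}[Proof of Proposition \ref{quant} when $1-2d\ge1/200$]
As in \cite{oppT}, we use pieces of about a quarter of a relator. Here we also single out a fifth, short piece.

Let $k=\lceil1/\tau\rceil$, and let $j$ be the largest odd integer with $(8k+1)j\le l-3$. Put
\[
S=\cA_j\cup\cB_j,\qquad U=U'=(\cA_j\cB_j)^k,\qquad V=V'=(\cB_j\cA_j)^k.
\]
Since $j$ is odd, $S$ generates $G$ by Lemma \ref{even}. Each of the $2k$ blocks of a uniform element of $U$ or $V$ is uniform on half of $S$. So we may take $L=4k$ in Lemma \ref{pentagon}.

Let $g=a^{-1}b^{\,l-2-(8k+1)j}$ and $g'=a^{-1}$. The words $sguu'(g'vv')^{-1}$ are distinct, cyclically reduced and of length $l$. There are $(2m-1)^{l+O(1)}$ of them. Select words with probability $q=l^{-1}(2m-1)^{-(1-d)l}$. Let $W$ be $1/q$ on the selected tuples and $0$ on the others.

The expected number of selected tuples is $(2m-1)^{dl+o(l)}$. Let $D$ be this number divided by $|S\times U|$. Since $\frac{2k+1}{8k+1}\le\frac14+\frac\tau2$, we have
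\[
D\ge(2m-1)^{\tau l/2-o(l)}.
\]
Each row mean and each column mean of $K$ is a binomial variable of expectation at least $D$, divided by its expectation. By Chernoff's inequality, a.a.s.\ they are all $1+o(1)$, uniformly. In particular, $K-1$ has norm at most $3$ on $L_1$ and $L_\infty$.

In orthonormal bases, $K-1$ is a sum of independent centered matrices $Z_i$, one for each tuple. Each $Z_i$ has at most one nonzero entry. The quantities $\|Z_i\|$, $\|\sum\EE Z_iZ_i^*\|$ and $\|\sum\EE Z_i^*Z_i\|$ are all at most $1/D$. The matrix Bernstein inequality \cite[Theorem 1.6]{tropp} then gives, for $0<t\le1$,
\[
\mathbb P\big(\|K-1\|_{L_2\to L_2}\ge t\big)\le2|S\times U|\,e^{-Dt^2/3}.
\]
Thus a.a.s.\ $\|K-1\|_{L_2\to L_2}\le(2m-1)^{-\tau l/5}\le\varepsilon_l$. On $X$-valued $L_p$ its norm is then at most
\[
3\Delta_{p,X}(\varepsilon_l)\le\frac{\tau}{100}\le\frac1{80k}.
\]
The same estimates hold for $K'$, and Lemma \ref{pentagon} applies.
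\end{proof}

\subsection{Densities near $1/2$}
Assume that $1-2d\le1/200$, and put
\[
n=\Big\lfloor\frac1{200(1-2d)}\Big\rfloor,\qquad\gamma=\frac1{96n}>2(1-2d).
\]
We construct triangles whose sides have length about $nl/2$. Orlef and Odrzyg\'o\'zd\'z \cite{oo} formed triangles from three square relators and estimated the resulting link by the trace method. Here the size of the diagram grows as $d\to1/2$. The use of large diagrams to gain expansion is motivated by \cite{lafforgue,lsw}.

\paragraph{The diagram.}
Tile the cylinder $(\RR/6n\ZZ)\times[0,n]$ by unit squares. This gives $n$ \emph{rows} of $6n$ cells each. Cut the bottom circle at $0$, $2n$ and $4n$ into three \emph{arcs}.

On the top circle, at each of the points $0$, $2n$ and $4n$, glue the $n$ edges on its left to the $n$ edges on its right by reflection. The top circle becomes a tripod, and the bottom edges are the only boundary edges.

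The columns are joined in pairs, which we call \emph{strands}. A strand starts at a boundary edge, passes through the rows $1,\dots,n,n,\dots,1$, and ends at a boundary edge of a different arc. Each pair of arcs is joined by $n$ strands.

Let $j=\lfloor l/4\rfloor$ and $\Lambda=|\cA_j|=(2m-1)^{l/4+O(1)}$. A \emph{labelling} assigns an element of $\cA_j$ to each horizontal edge, and reversing an edge inverts its label. To a vertical edge it assigns an element of $\cB_j$ or of a fixed $\Lambda$-element subset of $\cB_{l-3j}$, according to the parity of its horizontal coordinate. Thus every edge has $\Lambda$ possible labels. The boundary of each cell reads a cyclically reduced word of length $l$, and this word determines the four labels.

For each cell $c$, independently, form a set $R_c$ by selecting each cyclically reduced word of length $l$ with probability $q=\Lambda^{-2-\gamma}$. Since $(2+\gamma)/4>1-d$, we may assume that a.a.s.\ $\bigcup_cR_c\subset R$.

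For a labelling $\phi$, let $1+Y_c(\phi)$ be $1/q$ if the word of $c$ lies in $R_c$, and $0$ otherwise. For fixed $\phi$ we have $|Y_c|\le1/q$, and so
\begin{equation}\label{moments}
\EE Y_c=0,\qquad|\EE Y_c^i|\le q^{1-i}\quad(i\ge2).
\end{equation}

Number the arcs $0,1,2$ in any order, and let $u_0,u_1,u_2\in\cA_j^{2n}$ be their labels. For a set $\Omega$ of cells, write $Y_\Omega(u_0)$ and $Y_\Omega(u_0,u_1)$ for the averages of $\prod_{c\in\Omega}Y_c$ over all the other labels.

\begin{lem}\label{diagram}
A.a.s.\ the following hold for every nonempty $\Omega$.
\begin{enumerate}
\item[(a)] $|Y_\Omega(u_0)|\le\Lambda^{-1/8}$ for all $u_0$.
\item[(b)] If $\Omega$ misses some row, then $|Y_\Omega(u_0,u_1)|\le\Lambda^{-1/8}$ for all $u_0,u_1$.
\item[(c)] If $\Omega$ meets every row, then the kernel $Y_\Omega(u_0,u_1)$ has norm at most $\Lambda^{-n/20}$ on $L_2$.
\end{enumerate}
\end{lem}

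The proof turns moments into a minimization problem on the diagram. This technique comes from the study of graph matrices and random tensor networks \cite{amp,fln}.

\begin{proof}
The number of sets $\Omega$ is independent of $l$, so we fix one. Suppose that it meets $k$ rows. Put $t=17n$.

\emph{Step 1: a metric on partitions.}
For a partition $\sigma$ of $\{1,\dots,2t\}$, let $r(\sigma)$ be $2t$ minus the number of its blocks. Write $\hat0$ for the partition into singletons, $\hat1$ for the partition with one block, and $\vee$ for the finest common coarsening. Put
\[
D(\sigma,\sigma')=r(\sigma\vee\sigma')-\tfrac12r(\sigma)-\tfrac12r(\sigma').
\]
The number $r(\sigma)$ is the dimension of the span of the vectors $e_i-e_{i'}$ with $i,i'$ in a common block. The join corresponds to the sum of these spans. The dimension formula therefore gives
\[
r(\sigma\vee\sigma'')+r(\sigma')\le r(\sigma\vee\sigma')+r(\sigma'\vee\sigma''),
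\]
which is the triangle inequality for $D$.

We have $D(\sigma,\hat0)=r(\sigma)/2$, which is at least $t/2$ if $\sigma$ has no singletons. The pairings
\[
\alpha=\{1,2\}\{3,4\}\cdots\{2t-1,2t\},\qquad\alpha'=\{2,3\}\{4,5\}\cdots\{2t,1\}
\]
satisfy $D(\alpha,\hat0)=D(\alpha',\hat0)=t/2$ and $D(\alpha,\alpha')=t-1$.

\emph{Step 2: the moments.}
Assign a partition $\beta_e$ to each boundary edge $e$, according to its arc:
\[
\begin{array}{c|ccc}
&\text{arc }0&\text{arc }1&\text{arc }2\\\hline
\text{(a)}&\hat1&\hat0&\hat0\\
\text{(b)}&\hat1&\hat1&\hat0\\
\text{(c)}&\alpha&\alpha'&\hat0
\end{array}
\]
Take uniformly random labellings $\phi_1,\dots,\phi_{2t}$, subject only to the condition that the labels of $e$ agree within each block of $\beta_e$. Let $\mathcal M$ be the expectation of $\prod_i\prod_{c\in\Omega}Y_c(\phi_i)$ over the labellings and the sets $R_c$. In cases (a) and (b), $\mathcal M$ is the expected mean of $Y_\Omega^{2t}$. In case (c), it is $\EE\operatorname{tr}(Y_\Omega Y_\Omega^*)^t$.

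For $c\in\Omega$, let $\sigma_c$ be the partition recording which of the $2t$ words of $c$ coincide. For $c\notin\Omega$, put $\sigma_c=\hat0$. By \eqref{moments}, the expectation over the sets $R_c$ vanishes if some $\sigma_c$ with $c\in\Omega$ has a singleton. Otherwise its modulus is at most $\Lambda^{(2+\gamma)\sum r(\sigma_c)}$.

The probability of a given family $(\sigma_c)$ is at most a product over the edges. An interior edge between $c$ and $c'$ contributes $\Lambda^{-r(\sigma_c\vee\sigma_{c'})}$. A boundary edge $e$ of $c$ contributes $\Lambda^{r(\beta_e)-r(\sigma_c\vee\beta_e)}$.

Distribute the exponent $2r(\sigma_c)$ equally among the four edges of $c$. The contribution of the family to $\mathcal M$ is then at most $\Lambda^{\gamma\sum r(\sigma_c)-\Phi}$, where
\[
\Phi=\sum_{\text{interior edges}}D(\sigma_c,\sigma_{c'})+\sum_{\text{boundary edges}}\big(D(\sigma_c,\beta_e)-D(\beta_e,\hat0)\big).
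\]
The number of families is independent of $l$. Since $|\Omega|\le6nk$, we have
\begin{equation}\label{area}
\gamma\sum_cr(\sigma_c)\le\gamma\cdot6nk\cdot2t=kt/8.
\end{equation}

\emph{Step 3: lower bounds for $\Phi$.}
Let $C_i$ be the $D$-length of the closed path of partitions along row $i$. For a strand with ends $e$ and $e'$, consider the path from $\beta_e$ through the partitions of its cells to $\beta_{e'}$. Its \emph{excess} is its $D$-length minus $D(\beta_e,\hat0)+D(\beta_{e'},\hat0)$. Every vertical edge belongs to one row, and every horizontal edge to one strand. Hence $\Phi$ is the sum of all the $C_i$ and all the excesses.

In cases (a) and (b), the path of every strand contains $\hat0$: at one end in case (a), and in the missed row in case (b). So all excesses are nonnegative.

If no row is contained in $\Omega$, then each of the $k$ rows meeting $\Omega$ contains both $\hat0$ and a partition without singletons. These rows have $C_i\ge t$, so $\Phi\ge kt$.

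Suppose that some row is contained in $\Omega$, and consider a strand from arc $2$ to arc $1$. It starts at $\hat0$ and meets $\Omega$ on its way up. It then returns to $\hat0$: at its end in case (a), and on its way down in case (b). Its excess is therefore at least $t$. There are $n$ such strands, so again $\Phi\ge nt\ge kt$. By \eqref{area}, in cases (a) and (b) we get
\[
\mathcal M=O(\Lambda^{-t/2}).
\]

In case (c), divide the strands into $n$ triples, each containing one strand for each pair of arcs. Let $X_i$ be the total excess of the $i$th triple. The triangle inequality gives $X_i\ge-1$.

Let $\sigma$ be the partition of a cell of $\Omega$ in row $i$. Every partition in that row is within $C_i/2$ of $\sigma$, and all three strands pass through the row. Hence
\begin{align*}
X_i&\ge2\big(D(\alpha,\sigma)+D(\alpha',\sigma)+D(\hat0,\sigma)\big)-3C_i-2t\\
&\ge t-2-3C_i.
\end{align*}
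Consequently
\[
X_i+C_i=\tfrac13(X_i+3C_i)+\tfrac23X_i\ge\frac{t-4}3\ge\frac t4.
\]
Summing over $i$ gives $\Phi\ge nt/4$. By \eqref{area}, in case (c) we get
\[
\mathcal M=O(\Lambda^{-nt/8}).
\]

\emph{Step 4: conclusion.}
There are at most $\Lambda^{4n}$ choices of $(u_0,u_1)$. By Markov's inequality, (a) or (b) fails with probability $O(\Lambda^{4n+t/4-t/2})=o(1)$. Since $\|Y_\Omega\|^{2t}\le\operatorname{tr}(Y_\Omega Y_\Omega^*)^t$, statement (c) fails with probability $O(\Lambda^{nt/10-nt/8})=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{quant} when $1-2d\le1/200$]
Let $S=\cA_j^{2n}$, mapped to $G$ by taking products. By Lemma \ref{even}, $S$ generates a subgroup $H$ of index at most $2$.

Number the arcs cyclically. Let $W(u_0,u_1,u_2)$ be the average of $\prod_c(1+Y_c)$ over the interior labels. If $W>0$, then there is a labelling in which every cell reads a relator. The word on the top circle is freely trivial, so $u_0u_1u_2=1$ in $G$.

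We apply Lemma \ref{pentagon} with $U=V=\{1\}$, $g=g'=1$ and $L=1$, taking $s=u_0$, $u'=u_1$ and $v'=u_2^{-1}$. Expanding the product gives
\[
K-1=\sum_{\Omega\ne\emptyset}Y_\Omega(u_0,u_1).
\]
By Lemma \ref{diagram}(a), applied to each arc, all row and column means of $K$ are $1+o(1)$, uniformly.

Write $K-1=K_1+K_2$, where $K_1$ collects the sets $\Omega$ that miss a row. By (b), $K_1$ is uniformly $o(1)$. So its norm on $X$-valued $L_p$ is $o(1)$, uniformly in $X$ and $p$. It also follows that $K_2$ has norm at most $3$ on $L_1$ and $L_\infty$. By (c) and the inequality $n\ge1/(400(1-2d))$, for large $l$ we have
\[
\|K_2\|_{L_2\to L_2}\le(2m-1)^{-nl/80+O(1)}\le\varepsilon_l.
\]
Thus $K-1$ has norm at most $o(1)+3\Delta_{p,X}(\varepsilon_l)\le1/20$ on $X$-valued $L_p$. The same holds for $K'-1$.

In any affine isometric action of $G$ on $X$, the subgroup $H$ therefore fixes a point. The $G$-orbit of this point is finite, and its barycenter is fixed by $G$.
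\end{proof}

\section{Other applications}

\subsection{Kazhdan constants}
Under the hypotheses of Theorem \ref{main}, the operator $I-M(\delta M)^{-1}\delta$ is a bounded projection of $X$ onto the subspace $X^G$ of invariant vectors. By \eqref{apriori}, for every $v\in X$,
\[
\max_{s\in S}\|v-\pi_sv\|\ge\frac{1-\rho}{1+\rho}\operatorname{dist}(v,X^G).
\]

\subsection{Uniformly bounded representations}
Let $\pi$ be a representation on a Hilbert space with $\sup_g\|\pi_g\|\le C$. It is isometric for the equivalent norm $\sup_g\|\pi_gv\|$, and the renormed space $X$ satisfies $\Delta_{2,X}(\varepsilon)\le C\varepsilon$. Proposition \ref{quant} therefore gives the following. The corresponding bound in \cite{nowak} is $\sqrt2$, for $d>1/3$.

\begin{cor}
Let $1/4<d<1/2$ and $\tau=d-1/4$. A.a.s.\ a random group satisfies $H^1(G,\pi)=0$ for every representation $\pi$ on a Hilbert space with
\[
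\sup_{g\in G}\|\pi_g\|\le\frac{\tau}{300}\,(2m-1)^{10^{-4}\tau l/(1-2d)}.
\]
\end{cor}

\end{document}
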